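\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Os}{\mathscr O}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\Alt}{Alt}
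\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\can}{can}

\title{Twisting of arbitrary affine algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Hopf $2$-cocycles $J$ for an arbitrary complex affine algebraic group $G$. Up to gauge equivalence, $J$ is the product of a minimal cocycle on a subgroup $S$ whose identity component is a torus and the quantization of an $S$-invariant nilpotent solution of the classical Yang--Baxter equation. These data are unique up to conjugacy. The main step, proved by reduction modulo $p$, is that a reductive group with a minimal cocycle has toral identity component. This answers a question of Etingof and Gelaki. We deduce that the one-sided and two-sided twists of $\Os(G)$ are always Noetherian. For connected $G$, all the algebras $\Os(G)_J$ are domains if and only if $\pi_1(G)$ is torsion free. For connected solvable $G$ we prove Gelaki's normal form conjecture, without assuming that $J$ is minimal.
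\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Hopf $2$-cocycle $J$ for a complex {\bf affine algebraic group} $G$ is a tensor structure on the forgetful functor of $\Rep(G)$. It gives rise to a twisted function algebra $\Os(G)_J$ and to a cotriangular Hopf algebra ${}_J\Os(G)_J$. Such cocycles have been classified for finite groups \cite{Mo}, unipotent groups \cite{EG2}, connected nilpotent groups \cite{G1}, $\mathrm{SL}_3$ \cite{O}, and groups whose identity component is a torus \cite{G4}. For connected solvable groups, \cite{G3} treats the cocycles whose toral part is centrally supported and leaves the others as \cite[Question~4.16]{G3}. A basic obstacle in general is \cite[Question~7.2]{EG1}: if a {\bf reductive} group has a minimal cocycle, is its identity component a torus? This is proved in \cite{G4} for deformations of the trivial cocycle. A related problem from \cite{EG1}, the unipotency of the squared antipode, was recently settled in \cite{EG3}.

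The ring theory is known in a similar range. Both twisted algebras are Noetherian domains when $G$ is connected nilpotent \cite{G1,G2}; see also \cite{BG}. The main structural theorem of \cite{G3} presents $\Os(G)_J$, for {\bf connected solvable} $G$, as an iterated differential Ore extension of a quantum torus. Hence it is a Noetherian domain in that case \cite[Theorem~4.3 and Corollary~4.4]{G3}. Noetherianity and the domain property for other groups are the subject of \cite[Question~6.1(2)--(3)]{G1}. An exact normal form in the solvable case is predicted by \cite[Conjecture~5.6]{G3}, and is proved there when the unipotent radical has dimension at most one.

This paper removes the restrictions on $G$ from the classification and from the Noetherianity theorem, finds the exact range of the domain property, and proves the normal form conjecture.

We begin with reductive groups. In Theorem~\ref{thm:torus} we answer \cite[Question~7.2]{EG1} affirmatively. The key observation is Theorem~\ref{thm:finite}: over a finite field, a pigeonhole argument with Frobenius twists forces every dimension-preserving fiber functor to have finite support. For compact Lie groups, Corollary~\ref{cor:compact} then answers a question raised in \cite{NT}.

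Next we let $G$ be {\bf arbitrary}. In Theorem~\ref{thm:class} we show that
\[
(S,\sigma,r)\longmapsto J_f(r)*\sigma
\]
is a bijection from conjugacy classes of triples to gauge classes of Hopf $2$-cocycles, and we compute the support. Here $S^\circ$ is a torus, $\sigma$ is a gauge class of minimal cocycles on $S$, and $r$ is an $S$-invariant nilpotent solution of the classical Yang--Baxter equation, with quantization $J_f(r)$. By Proposition~\ref{prop:toral}, $\sigma$ is in turn the product of an abelian twist and a twist of a finite group.

In Theorem~\ref{thm:noeth} we deduce that every twist of a finitely generated commutative $G$-algebra is Noetherian. This includes $\Os(G)_J$ and ${}_J\Os(G)_J$. In Theorem~\ref{thm:domain} we show that, for connected $G$, all the algebras $\Os(G)_J$ are domains exactly when $\pi_1(G)$ is torsion free. For connected solvable $G$, Theorem~\ref{thm:normal} sharpens the Ore presentation of \cite{G3} to an isomorphism
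\[
\Os(G)_J\cong A(\Lambda,\eta;V,\ell,\omega)
\]
with a quantum differential algebra, for every $J$. We do not determine the isomorphism types of the algebras $\Os(G)_J$ for nonsolvable $G$, and we do not treat fiber functors that change dimensions.

Several ingredients are adapted from earlier work. The use of Steinberg modules in Lemma~\ref{lem:nonzero} is borrowed from the theory of abelian envelopes of tilting modules \cite{BEO}. For constant groups, Lemma~\ref{lem:scheme}(2) is close to results of \cite{AEGN}. The induction in Proposition~\ref{prop:exist} follows the deformation arguments of \cite{Dr} and \cite[\S6]{EG1}, and the uniqueness proof is modeled on Luna's slice theorem \cite{L}. The normal family goes back to McConnell \cite{McC}. We also rely on the results of \cite{G3} on simplicity, primitive ideals and derivations.

Section~\ref{sec:prelim} sets up notation and proves four auxiliary lemmas. Section~\ref{sec:red} deals with reductive groups, and Section~\ref{sec:class} contains the classification. Section~\ref{sec:ring} treats the Noetherian and domain properties, and Section~\ref{sec:normal} the normal form.

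\section{Preliminaries}\label{sec:prelim}

The ground field is $\C$ unless another is specified. Reductive groups need not be connected. All modules over groups are rational, and a $G$-algebra is a $G$-module algebra.

\subsection{Hopf \texorpdfstring{$2$}{2}-cocycles in matrix form}

Let $\U_m(G)$ be the convolution algebra $(\Os(G)^{\otimes m})^*$. Its elements are the operators on $W_1\otimes\dots\otimes W_m$ that are natural in $W_i\in\Rep(G)$, and we write its product as juxtaposition. For a closed subgroup $H$ we regard $\U_m(H)$ as a subalgebra of $\U_m(G)$.

A {\bf Hopf $2$-cocycle} is a normalized invertible $J\in\U_2(G)$ with $J^{12,3}J^{12}=J^{1,23}J^{23}$. A normalized invertible $x\in\U_1(G)$ acts by the {\bf gauge transformation} $J^x:=\Delta(x)J(x^{-1}\otimes x^{-1})$. If $B$ is a $G$-algebra with product $m$, then $B_J$ is $B$ with product $m\circ J$. We obtain $\Os(G)_J$ from the action by right translations, and $G$ still acts on it by left translations.

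Let $X_W\in\End(W)\otimes\Os(G)_J$ be the matrix of coefficients of $W$. It is invertible, and
\begin{equation}\label{eq:X}
X_W^1X_{W'}^2=X_{W\otimes W'}J,\qquad g\cdot X_W=g^{-1}X_W,\qquad (W\otimes\Os(G)_J)^G=X_WW .
\end{equation}
The $G$-algebra isomorphisms $\Os(G)_J\to\Os(G)_{J'}$ are exactly the maps $\phi_x:X_W\mapsto X_Wx$ with $J'=J^x$.

The cocycle $J$ is {\bf minimal} if the form $J_{21}^{-1}J$ is nondegenerate. We use the following facts from \cite[Theorems~3.1 and~3.5]{G1} and \cite[\S3]{G3}. Every $J$ is gauge equivalent to a minimal cocycle $\sigma$ on a closed subgroup $H$, its {\bf support}. The algebra $\Os(H)_\sigma$ is simple. The algebra $\Os(G)_\sigma$ is semiprime, its center is $\Os(G/H)$, and its maximal ideals are the ideals $I(gH)$ of the cosets. It has a nonzero finite-dimensional module if and only if $H$ is finite.

\begin{lemma}\label{lem:gauge}
Let $\sigma,\sigma'$ be minimal cocycles on closed subgroups $H,H'\subseteq G$, and let $\sigma'=\sigma^x$ with $x\in\U_1(G)$. Then $x=ga$, where $g\in G$, $gHg^{-1}=H'$ and $a\in\U_1(H)$.
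\end{lemma}

\begin{proof}
The ideal $\phi_x(I(H))$ is maximal, so it equals $I(g^{-1}H')$ for some $g$. For $a:=g^{-1}x$ we get $\phi_a(I(H))=I(g^{-1}H'g)$. Comparing stabilizers in $G$ gives $H=g^{-1}H'g$. Hence $a=\varepsilon\circ\phi_a$ vanishes on $I(H)$.
\end{proof}

\subsection{Galois objects}

Let $G$ be an affine group scheme of finite type over a field $k$. A nonzero $G$-algebra $A$ is a {\bf Galois object} if
\[
\can:A\otimes A\to A\otimes\Os(G),\qquad b\otimes a\mapsto\bigl(g\mapsto g(b)a\bigr),
\]
is bijective. In that case $A^G=k$, and every equivariant $A$-module $M$ is free on $M^G$. Moreover $F_A(W):=(W\otimes A)^G$ is a fiber functor on $\Rep(G)$ \cite{Sch,U}. The algebras $\Os(G)_J$ are Galois objects.

\begin{lemma}\label{lem:quot}
Let $A$ be a Galois object and $\mathfrak p$ an ideal such that $\bar A:=A/\mathfrak p$ is simple with center $k$. Then $\bar A$ is a Galois object for the stabilizer group scheme $\Sigma$ of $\mathfrak p$.
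\end{lemma}

\begin{proof}
The coaction extends to an $\Os(G)$-algebra automorphism $\rho$ of $A\otimes\Os(G)$. We have $\can(A\otimes\mathfrak p)=\mathfrak p\otimes\Os(G)$. Also $\can(\mathfrak p\otimes A)=\rho(\mathfrak p)\rho(A)(A\otimes1)=\rho(\mathfrak p\otimes\Os(G))$, which is a two-sided ideal. Since $\bar A$ is central simple, its image in $\bar A\otimes\Os(G)$ has the form $\bar A\otimes I$. By construction $I$ is the ideal of $\Sigma$. So $\can$ induces a bijection $\bar A\otimes\bar A\to\bar A\otimes\Os(\Sigma)$.
\end{proof}

\subsection{The general linear group}

Let $J$ be a cocycle for $\GL(V)$, let $\tau$ be the flip of $V\otimes V$, and put
\[
c(J):=J^{-1}\tau J\in\End(V\otimes V).
\]
Write $X:=X_V$. By \eqref{eq:X}, $X^{(m)}:=X^1X^2\cdots X^m$ equals $X_{V^{\otimes m}}J_m$ for some $J_m\in\GL(V^{\otimes m})$. In the representation $\rho_J(w):=J_m^{-1}wJ_m$ of the symmetric group $\mathfrak S_m$, adjacent transpositions act by $c(J)$. The entries of $X^{(m)}$ span the space $\B_m$ of homogeneous polynomials of degree $m$. By Schur--Weyl duality, $\varphi\mapsto\varphi(X^{(m)})$ identifies
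\begin{equation}\label{eq:dual}
\B_m^*=\{\Phi\in\End(V^{\otimes m})\mid w\Phi=\Phi\rho_J(w)\text{ for all }w\in\mathfrak S_m\}.
\end{equation}
The determinant $D$ is a unit of $\Os(\GL(V))_J$, and $DXD^{-1}=X\theta$ for some $\theta\in\GL(V)$. With $\B:=\bigoplus_m\B_m$ we have $\Os(\GL(V))_J=\B[D^{-1}]$. Let $\GL(V)$ act on $\End(V\otimes V)$ by conjugation.

\begin{lemma}\label{lem:c}
Restriction to $V$ is a bijection from $\{x\mid J^x=J'\}$ to $\{y\in\GL(V)\mid y\cdot c(J)=c(J')\}$.
\end{lemma}

\begin{proof}
Clearly $c(J^x)=x|_V\cdot c(J)$. Conversely, by \eqref{eq:dual}, an element $y$ of the second set defines an equivariant isomorphism $X\mapsto Xy$ between the two algebras $\B$. It rescales $D$, so it extends uniquely to the localizations.
\end{proof}

\subsection{Nilpotent \texorpdfstring{$r$}{r}-matrices and their quantization}\label{sec:quant}

Write $G=L\ltimes U$, with $L$ reductive and $U$ the unipotent radical, and let $\g:=\Lie(G)$. We call $r\in\wedge^2\g$ {\bf nilpotent} if $0$ lies in the closure of the $L$-orbit of its image $\bar r\in\wedge^2\Lie(L)$. For connected solvable $G$ this means $r\in\g\wedge\Lie(U)$.

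Suppose $G\subseteq\GL(V)$. An $L$-stable splitting of the socle filtration of $V$ gives a cocharacter $\gamma_0$ of $\GL(V)$ such that $\lim_{t\to0}\Ad\gamma_0(t)$ is the projection $G\to L$.

\begin{lemma}\label{lem:nilp}
Let $S\subseteq G\subseteq\GL(V)$ with $S$ reductive, and let $r\in(\wedge^2\g)^S$. The following are equivalent:
\begin{enumerate}
\item $r$ is nilpotent for $G$.
\item $r$ is nilpotent for $\GL(V)$.
\item $r$ has only positive weights for some cocharacter $\gamma$ of $\GL(V)$ commuting with $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using $\gamma_0$, we see that $r$ and $\bar r$ are simultaneously nilpotent for $\GL(V)$. So (1) implies (2). Suppose that (1) fails. Choose a Hermitian metric on $V$ for which $L$ is self-adjoint, and put $\mathfrak l:=\Lie(L)$. A vector $r'\ne0$ of minimal length in $\overline{L\bar r}$ satisfies $\langle x\cdot r',r'\rangle=0$ for $x\in\mathfrak l$. The same holds for $x\in\mathfrak l^\perp$, since $[\mathfrak l^\perp,\mathfrak l]\subseteq\mathfrak l^\perp$. By \cite{KN} the $\GL(V)$-orbit of $r'$ is closed, so (2) fails.

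Clearly (3) implies (2). If (2) holds and $r\ne0$, then $S$ lies in Kempf's optimal parabolic subgroup for $r$ \cite{K}, hence in one of its Levi subgroups. The corresponding optimal cocharacter satisfies (3).
\end{proof}

Fix an Etingof--Kazhdan quantization formula $J_f(r)=1+r/2+\cdots$; see \cite[\S5]{EG1} and \cite[\S\S1.3--1.4]{EK}. Its term of degree $k$ is a universal linear combination of expressions obtained by multiplying the $2k$ legs of $r^{\otimes k}$ into two tensor factors, with at least one leg in each. Write
\[
E(r):=J_f(r)^{12,3}J_f(r)^{12}-J_f(r)^{1,23}J_f(r)^{23}=\sum_{k\ge2}E_k(r),
\]
with $E_k$ homogeneous of degree $k$. The quantization theorem says that $\CYB(r)=0$ implies $E_k(r)=0$ for all $k$, for Lie algebras over any local Artinian $\C$-algebra. A direct computation shows that the antisymmetrization $\Alt E_2(r)$ is a fixed nonzero multiple of $\CYB(r)$. By Lemma~\ref{lem:nilp}(3), if $r$ is nilpotent then the series $J_f(r)$ terminates on each pair of modules.

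\section{Minimal Hopf \texorpdfstring{$2$}{2}-cocycles for reductive groups}\label{sec:red}

\subsection{Galois objects over finite fields}

\begin{theorem}\label{thm:finite}
Let $k$ be a finite field, and let $A$ be a finitely generated $\GL_n$-Galois object over $k$ with $\dim F_A(W)=\dim W$ for all $W$. Let $\Omega\supseteq k$ be a field, and let $\bar A$ be a simple quotient of $A\otimes\Omega$ with center $\Omega$. Then $\bar A$ is a Galois object for a {\bf finite} subgroup scheme $\Sigma\subset\GL_{n,\Omega}$.
\end{theorem}

\begin{proof}
Let $q:=|k|$, and let $g^{[i]}$ be obtained from $g$ by raising all entries to the power $q^i$. Let $V_i$ be the $n$-dimensional module $g\mapsto g^{[i]}$. A basis of $F_A(V_i)$ forms the columns of a matrix $X_i\in\GL_n(A)$ with $g\cdot X_i=(g^{[i]})^{-1}X_i$. Therefore
\[
\pi_i:A\to M_n(k)\otimes A,\qquad \pi_i(a):=X_i^{-1}aX_i,
\]
is an equivariant algebra homomorphism, where the action on $M_n(k)$ is trivial.

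Let $M\subset A$ be a finite-dimensional submodule that generates $A$. Then $\pi_i$ is determined by its restriction to $M$. This restriction lies in the {\bf finite set} $M_n(k)\otimes F_A(M^*)$. Hence $\pi_i=\pi_j$ for some $i<j$. This says that $Z:=X_jX_i^{-1}$ has central entries. Moreover $g\cdot Z=(g^{[j]})^{-1}Zg^{[i]}$.

By Lemma~\ref{lem:quot}, $\bar A$ is Galois for a subgroup scheme $\Sigma$. The image $\bar Z$ of $Z$ lies in $\GL_n(\Omega)$, so $\Sigma$ fixes it. Thus $g^{[j]}=\bar Zg^{[i]}\bar Z^{-1}$ on $\Sigma$. These equations express the $q^j$-th power of each matrix entry as a polynomial of degree $q^i$. So $\Sigma$ is finite.
\end{proof}

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}

Let $G\subseteq\GL_n$ be reductive, and let $J$ be any cocycle for $G$. Put $A:=\Os(G)_J$ and $\tilde A:=\Os(\GL_n)_J$. Since $\GL_n/G$ is affine, $G$ is the stabilizer of a vector $t$ with closed orbit $O$ in a $\GL_n$-module $W$ defined over $\Z$. The entries of $z:=X_Wt$ lie in $\Os(\GL_n/G)$, and multiplication by such functions is undeformed. So these entries are central, $z$ satisfies the equations of $O$, and $A=\tilde A/(z-t)$.

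For a subring $R\subset\C$, let $\B_R$ be the $R$-algebra generated by the entries of $X$, and let $\tilde A_R$ be generated by $\B_R$ and $D^{-1}$. Let $\epsilon\in\mathbb Q\mathfrak S_n$ be the antisymmetrizing idempotent. We take $R$ finitely generated and {\bf large}, meaning that it contains a finite set of numbers which we may increase at will. To begin with we require the following:
\begin{itemize}
\item $t$, $c(J)$, $\epsilon J_n$ and $\theta^{\pm1}$ have entries in $R$, and $D\in\B_R$.
\item $X^{-1}$ and $z$ have entries in $\tilde A_R$.
\item The equations of $O$ are defined over $R$, and they cut out the orbit of $t$ in each geometric fiber.
\end{itemize}
Let $G_R$ be the stabilizer scheme of $t$, and put $A_R:=\tilde A_R/(z-t)$. Since $A=\varinjlim A_R$, any finite set of identities in $A$, or in $A\otimes\Os(G)$, holds over $R$ when $R$ is large.

By Cassels' theorem \cite{C}, $R$ embeds in $\Z_p$ for infinitely many $p$. Fix such an embedding with $p>n+1$, and extend it to an isomorphism $\C\cong\overline{\mathbb Q}_p$. Thus $R\subset\Z_p\subset\C$.

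\begin{lemma}\label{lem:nonzero}
We have $1\notin p\tilde A_{\Z_p}$.
\end{lemma}

\begin{proof}
Otherwise $D^j\in p\B_{\Z_p}$ for some $j\ge1$, because $D$ normalizes $\B_{\Z_p}$. Choose $q=p^s>j$, and put
\[
\lambda:=(q-1)(n-1,\dots,1,0)+(j,\dots,j),\qquad N:=|\lambda|.
\]
The simple module $L$ of highest weight $\lambda$ over $\mathbb F_p$ is a Steinberg module tensored with a power of the determinant. It has the Weyl character, and it is simple, projective and injective over the $s$-th Frobenius kernel. So every module is the direct sum of a module $L\otimes M^{[s]}$ and a module that does not have $L$ as a composition factor \cite[II.10.2--10.5]{J}. Here $M^{[s]}$ denotes a Frobenius twist.

Suppose the module is polynomial of degree $N$, and let $\nu$ be a weight of $M$. Then $\sum\nu_i=0$. All the weights $w\lambda+q\nu$, $w\in\mathfrak S_n$, occur in the module, so $j+q\nu_i\ge0$ for all $i$. Hence $\nu=0$ and $M$ is trivial. It follows that $\End(L)$ is a block of the Schur algebra of degree $N$ over $\mathbb F_p$. It lifts to a block of the Schur algebra over $\Z_p$, which is again a matrix algebra. Its central idempotent $e$ is the projection onto the $\lambda$-isotypic part in characteristic zero.

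Let $\mathcal V:=(\Z_p^n)^{\otimes N}$, and let $\mathcal E$ be the commutant of the Schur algebra in $\End(\mathcal V)$. Then $e\in\mathcal E$, and $e\mathcal E$ is a matrix algebra over $\Z_p$. By \cite[Theorem~4.1]{DP}, $\mathcal E$ is the image of $\Z_p\mathfrak S_N$. Hence $\mathcal E$ also acts on $\mathcal V$ through $\rho_J$. The $e\mathcal E$-lattices $\rho_J(e)\mathcal V$ and $e\mathcal V$ have the same rank, so they are isomorphic. This gives an integral matrix $\Phi$ in the space \eqref{eq:dual} with $\Phi\mathcal V=e\mathcal V$. Write $\Phi=\varphi(X^{(N)})$. Then $\varphi$ is integral on the degree $N$ part of $\B_{\Z_p}$.

Consider the idempotent $f:=1\otimes\epsilon^{\otimes j}\in\mathcal E$. Since $\epsilon X^{(n)}=D\,\epsilon J_n$, the entries of $fX^{(N)}$ lie in $\B_{\Z_p}D^j\subseteq p\B_{\Z_p}$. So $f\Phi\equiv0\pmod p$. Thus the idempotent $fe$ vanishes modulo $p$, and hence vanishes. This is false, since the simple module of highest weight $\lambda$ occurs in $V^{\otimes(N-nj)}\otimes\det^j$, where $V=\C^n$.
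\end{proof}

\begin{proposition}\label{prop:reduce}
For every large $R$ there exist
\begin{itemize}
\item a homomorphism from $R$ to an algebraically closed field $\Omega$ of characteristic $p>2$,
\item a finite subgroup scheme $\Sigma\subset G_\Omega$, and
\item a $\Sigma$-equivariant surjection $A_R\otimes_R\Omega\to\bar A$,
\end{itemize}
such that $\bar A$ is a matrix algebra over $\Omega$ and a $\Sigma$-Galois object.
\end{proposition}

\begin{proof}
The space \eqref{eq:dual} is defined over $\mathbb Q_p$, so $\tilde A_{\Z_p}\otimes_{\Z_p}\C=\tilde A$. By flatness, the map $\can$ for $\tilde A_{\Z_p}$ is injective. The functions $f$ for which $1\otimes f$ lies in its image form a subalgebra. This subalgebra contains $\det g=(g\cdot D^{-1})D$ and the entries of $g^{-1}=(g\cdot X)X^{-1}$. So $\can$ is bijective. By Lemma~\ref{lem:nonzero}, $\tilde A_p:=\tilde A_{\Z_p}/p$ is a finitely generated $\GL_n$-Galois object over $\mathbb F_p$.

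Its fiber functor sends the $i$-th tensor power of the standard module to the column space of $X^{(i)}$, with $\mathfrak S_i$ acting through $\rho_J$. For $i\le n<p$, the rank of the antisymmetrizer is unchanged by reduction. So the $i$-th exterior power goes to a space of dimension $\binom ni$. The exterior powers and $\det^{-1}$ generate the Grothendieck ring, so the functor preserves all dimensions.

Take a simple quotient of $\tilde A_p$ and extend scalars from its center to an algebraic closure $\Omega$. By Theorem~\ref{thm:finite}, the result $\bar A$ is Galois for a finite $\Sigma$. In particular it is a matrix algebra. The image $\bar z$ of $z$ is an $\Omega$-point of the orbit of $t$. After composing the quotient map with an element of $\GL_n(\Omega)$, we may assume $\bar z=t$. Then the map factors through $A_R\otimes_R\Omega$. Since $g\cdot z=g^{-1}z$, the group scheme $\Sigma$ fixes $t$.
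\end{proof}

\subsection{The torus theorem}

\begin{lemma}\label{lem:scheme}
Let $\Sigma$ be a finite group scheme over an algebraically closed field $\Omega$ of characteristic $p>2$. Suppose it has a Galois object $\bar A$ which is a matrix algebra. Then the following hold:
\begin{enumerate}
\item $\Lie(\Sigma)$ has no nonzero $\Sigma$-stable subalgebra $\mathfrak n$ with nondegenerate Killing form.
\item If $N\subseteq\Sigma$ is a normal \'etale subgroup, then $[N,N]$ has order prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dualizing $\can$ gives a bijection
\begin{equation}\label{eq:indep}
\Os(\Sigma)^*\otimes\bar A\to\End(\bar A),\qquad \xi\otimes a\mapsto\bigl(b\mapsto\xi(b)a\bigr).
\end{equation}

(1) Derivations of $\bar A$ are inner, so $\hat{\mathfrak n}:=\{a\in\bar A\mid\ad a\in\mathfrak n\}$ is a central extension of $\mathfrak n$ by $\Omega$. Since the Killing form is nondegenerate, $\mathfrak n$ is perfect and all its derivations are inner \cite[Ch.~I]{Se}. Hence $H^2(\mathfrak n,\Omega)=0$. So $[\hat{\mathfrak n},\hat{\mathfrak n}]$ is a $\Sigma$-stable complement to $\Omega$, and it gives an equivariant section $x\mapsto a_x$. Let $x_i$ and $x^i$ be dual bases of $\mathfrak n$. The element $C:=\sum a_{x_i}a_{x^i}$ is $\Sigma$-invariant, hence a scalar. Therefore, for all $b$,
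\[
0=[C,b]=\sum_i x_ix^i(b)+2\sum_i x_i(b)a_{x^i}.
\]
The elements $1$ and $a_{x^i}$ are linearly independent, so \eqref{eq:indep} forces $\mathfrak n=0$.

(2) For $x\in N$, let $\mathcal L_x:=\{u\in\bar A\mid ub=x(b)u\text{ for all }b\}$. By the Skolem--Noether theorem this is a line spanned by a unit, and $\mathcal L_x\mathcal L_y=\mathcal L_{xy}$. The connected group scheme $\Sigma^\circ$ centralizes $N$, so it acts on $\mathcal L_x$ by a character. This character is multiplicative in $x$, and so is trivial for $x\in[N,N]$.

If $x\in[N,N]$ has order $p$, there is a unique $u_x\in\mathcal L_x$ with $u_x^p=1$. The sum of all these $u_x$ is fixed by $\Sigma^\circ$ and by $\Sigma(\Omega)$. Hence it is a scalar $\kappa$, and $\sum_x x(b)u_x=b\kappa$ for all $b$. By \eqref{eq:indep} the sum must be empty.
\end{proof}

\begin{theorem}\label{thm:torus}
If a reductive group $G$ admits a minimal Hopf $2$-cocycle, then $G^\circ$ is a torus.
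\end{theorem}

\begin{proof}
Embed $G$ in $\GL_n$, and suppose that $G':=[G^\circ,G^\circ]\ne1$. By Jordan's theorem there is a $d$, depending only on $n$, such that $d$-th powers commute in every finite subgroup of $\GL_n(\C)$. The same holds for finite subgroups of $\GL_n(\Omega)$ of order prime to the characteristic, since their representations lift to characteristic zero. Put $e:=|G/G^\circ|$ and
\[
v(x_1,\dots,x_4):=[[x_1^e,x_2^e],[x_3^e,x_4^e]],\qquad w:=[v(x_1,\dots,x_4)^d,\,v(x_5,\dots,x_8)^d].
\]
Since $G'$ contains a nonabelian free group, some matrix entry $F$ of $w-1$ is a nonzero element of $\Os(G)^{\otimes8}$. Choose linearly independent $f_1,\dots,f_m\in\Os(G)$ whose span $M$ contains the matrix coefficients of $\g':=\Lie(G')$ and satisfies $F\in M^{\otimes8}$.

Write $\can^{-1}(1\otimes f_i)=\sum_{s,s'}\beta^i_{ss'}a_s\otimes a_{s'}$, with the $a_s\in A$ linearly independent. The matrices $\beta^i$ are linearly independent. The algebra $A$ is central simple, so Jacobson's density theorem gives identities $\sum_\nu b_{s\nu}a_{s'}b'_{s\nu}=\delta_{ss'}$.

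Take $R$ so large that all these expansions and identities hold over $R$. Assume that $R$ contains the inverses of a nonzero maximal minor of $(\beta^i_{ss'})$, of a nonzero coefficient of $F$, and of the discriminant of the Killing form of $\g'$. Assume also that $G'$ extends to a smooth closed normal subgroup scheme of $G_R$, and that $[x^e,y^e]$ maps $G_R^2$ into it. Now apply Proposition~\ref{prop:reduce}. The $a_s$ remain linearly independent in $\bar A$. Since $\can$ is injective for $\bar A$, it follows that
\begin{equation}\label{eq:dense}
f_1,\dots,f_m\ \text{ are linearly independent in }\Os(\Sigma).
\end{equation}

Let $N:=\Sigma\cap G'_\Omega$. By \eqref{eq:dense}, every $\Sigma$-stable subspace of $\g'_\Omega$ is $G_\Omega$-stable. So $\Lie(N)$ is an ideal of $\g'_\Omega$, and therefore has nondegenerate Killing form \cite[Ch.~I]{Se}. By Lemma~\ref{lem:scheme}(1), $N$ is \'etale. By Lemma~\ref{lem:scheme}(2), $[N,N]$ has order prime to $p$.

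The morphism $[x^e,y^e]$ maps $\Sigma^2$ into the constant group $N$. Hence $v$ maps $\Sigma^4$ into $[N,N]$, and $w$ is trivial on the scheme $\Sigma^8$. So $F$ vanishes on $\Sigma^8$, which contradicts \eqref{eq:dense}.
\end{proof}

A unitary dual $2$-cocycle on a compact group is called {\bf nondegenerate} if the associated twisted von Neumann algebra is a factor \cite{NT}.

\begin{corollary}\label{cor:compact}
A compact Lie group with a nondegenerate unitary dual $2$-cocycle has abelian identity component.
\end{corollary}

\begin{proof}
View the cocycle as a Hopf $2$-cocycle $J$ for the complexification $G$. The algebra $\Os(G)_J$ is weakly dense in the factor, so its center is $\C$. Write $J=\sigma^x$ with $\sigma$ minimal on $H$. By Chevalley's theorem, $H$ is the stabilizer of a line $l$ in a $G$-module $W$. The unitary operator $J_{21}^{-1}J$ preserves $W'\otimes xl$ for every $W'$. So it commutes with $1\otimes e$, where $e$ is the orthogonal projection onto $xl$. By \eqref{eq:X}, the entries of $X_WeX_W^{-1}$ are central, hence scalars. Thus $e$ commutes with $G$, the line $l$ is $G$-stable, and $H=G$. Theorem~\ref{thm:torus} applies.
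\end{proof}

\section{Hopf \texorpdfstring{$2$}{2}-cocycles for arbitrary groups}\label{sec:class}

We call $S$ {\bf virtually toral} if $S^\circ$ is a torus.

\begin{definition}
A {\bf twisting datum} for $G$ is a triple $\mathbf d=(S,\sigma,r)$, where
\begin{itemize}
\item $S\subseteq G$ is a closed virtually toral subgroup,
\item $\sigma$ is a minimal Hopf $2$-cocycle for $S$, and
\item $r\in(\wedge^2\Lie(G))^S$ is nilpotent and $\CYB(r)=0$.
\end{itemize}
Two data are {\bf equivalent} if they are $G$-conjugate up to a gauge transformation of $\sigma$ on $S$. Put
\[
J(\mathbf d):=J_f(r)\sigma,\qquad Q(\mathbf d):=SQ_r,
\]
where $Q_r$ is the smallest closed subgroup with $r\in\wedge^2\Lie(Q_r)$.
\end{definition}

Since $J_f(r)$ commutes with $\Delta(\U_1(S))$, the element $J(\mathbf d)$ is a Hopf $2$-cocycle for the group $Q(\mathbf d)$. For $g\in G$ and a gauge transformation $a\in\U_1(S)$, we have
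\begin{equation}\label{eq:equiv}
J(S,\sigma,r)^{ga}=J(gSg^{-1},\sigma^{ga},g\cdot r).
\end{equation}
In \S\S\ref{sec:coh}--\ref{sec:class-proof} we write $\bG:=\GL(V)$, $\g:=\Lie(\bG)$ and $\U_m:=\U_m(\bG)$.

\subsection{The deformation complex}\label{sec:coh}

Fix a virtually toral $S\subseteq\bG$ and a minimal cocycle $\sigma$ on $S$. Put $A:=\Os(S)_\sigma$, and write $Y_W$ for the matrix $X_W$ over $A$. Let the $(i,j)$ matrix coefficient of $W$ send $a\in A$ to the $(i,j)$ entry of $Y_WaY_W^{-1}$. By \eqref{eq:X}, this makes $A$ a module over the commutative algebra $\Os(S)$; it is the Miyashita--Ulbrich action. It is $S$-equivariant, where $S$ acts on $\Os(S)$ by conjugation. The augmentation ideal $\mathfrak m\subset\Os(S)$ kills $a$ exactly when $a$ is central, that is, when $a\in\C$.

\begin{lemma}\label{lem:split}
We have $A=\C\oplus A'$, where $A'$ is an $S$-stable $\Os(S)$-submodule on which some class function $\varphi\in\mathfrak m$ acts invertibly.
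\end{lemma}

\begin{proof}
Class functions preserve the isotypic components of $A$, which are finite-dimensional. Let $A_1$ be their generalized eigenspace for evaluation at $1$, and let $A'$ be the sum of the other generalized eigenspaces. There are countably many of these, so a general class function in $\mathfrak m$ acts invertibly on $A'$.

It remains to show that $A_1=\C$. The group $S$ has no nontrivial unipotent elements. So the class functions in $\mathfrak m$ have $1$ as their only common zero, and every element of $A_1$ is killed by a power of $\mathfrak m$. Hence it suffices to show that $M:=\{a\mid\mathfrak ma\subseteq\C\}$ equals $\C$.

For $a\in M$ there is $x_a\in\Lie(S)$ with $Y_WaY_W^{-1}=a+x_a$ for all $W$. Thus $\ad a$ is, up to sign, the action of $x_a$ on $A$. The map $a\mapsto x_a$ is equivariant with kernel $\C$, so the torus $S^\circ$ acts trivially on $M$. Hence $a$ lies in the finite-dimensional algebra $A^{S^\circ}$, and $\ad a$ has finitely many eigenvalues. A nonzero element of $\Lie(S)$ has infinitely many eigenvalues on $A$. So $x_a=0$ and $a\in\C$.
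\end{proof}

For a linear map $y:W\to W'$ between $S$-modules, put $\hat y:=Y_{W'}yY_W^{-1}$. This identifies $\Hom(W,W')$ with $(\Hom(W,W')\otimes A)^S$. The identification respects composition and fixes $S$-maps. By \eqref{eq:X},
\begin{equation}\label{eq:hat}
\bigl(\sigma(1\otimes y)\sigma^{-1}\bigr)^{\wedge}=Y^1\hat y^{\,2}(Y^1)^{-1},\qquad
\bigl(\sigma(y\otimes1)\sigma^{-1}\bigr)^{\wedge}=\hat y\otimes1 .
\end{equation}
Let $\pi(y)$ be the $\C$-component of $\hat y$ in the decomposition of Lemma~\ref{lem:split}. Then $\pi$ is a projection onto $S$-maps, and it commutes with composition with $S$-maps on either side. Moreover
\begin{equation}\label{eq:pi}
\pi\bigl(\sigma(1\otimes y)\sigma^{-1}\bigr)=1\otimes\pi(y),\qquad
\pi\bigl(\sigma(y\otimes1)\sigma^{-1}\bigr)=\pi(y)\otimes1 .
\end{equation}

Deformations of $\sigma$ on $\bG$ are governed by the differential $d_\sigma:\U_m\to\U_{m+1}$ given by
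\[
d_\sigma y:=\Ad(\sigma^{1,\,2\dots m+1})(1\otimes y)+\sum_{i=1}^m(-1)^i\Delta_i(y)+(-1)^{m+1}\Ad(\sigma^{1\dots m,\,m+1})(y\otimes1),
\]
where $\Delta_i$ is the coproduct in the $i$-th factor.

\begin{lemma}\label{lem:coh}
Every cocycle in $(\U_m,d_\sigma)$ is the sum of a coboundary and an element of $(\wedge^m\g)^S$. An $S$-invariant coboundary is killed by $\Alt$.
\end{lemma}

\begin{proof}
The map $y\mapsto\hat y$ identifies $\U_m$ with $\Hom_S(\Os(\bG)^{\otimes m},A)$. By \eqref{eq:hat}, $d_\sigma$ becomes the Hochschild differential, where $\Os(\bG)$ acts on $A$ through $\Os(S)$ on the left and through $\varepsilon$ on the right. The complex therefore splits according to $A=\C\oplus A'$.

Lift $\varphi$ to an $S$-invariant function on $\bG$. Its left and right actions on Hochschild cochains are homotopic, by the standard homotopy that inserts $\varphi$, and this homotopy is $S$-equivariant. On $A'$ the left action is invertible and the right action is zero. So the second summand is acyclic.

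The first summand is $\U_\bullet^S$ with the untwisted differential. By the Hochschild--Kostant--Rosenberg theorem and the reductivity of $S$, its cohomology is $(\wedge^\bullet\g)^S$, and $\Alt$ kills its coboundaries.
\end{proof}

\subsection{Degeneration and normalization}

Weights below refer to conjugation by a cocharacter $\gamma$ of $\bG$. Only finitely many weights occur on each tensor product of modules. If $\gamma$ commutes with $S$, then $d_\sigma$ and $\pi$ preserve weights.

\begin{proposition}\label{prop:degen}
Let $J$ be a Hopf $2$-cocycle for $\bG$. After a gauge transformation of $J$, there are a virtually toral $S$, a minimal cocycle $\sigma$ on $S$, and a cocharacter $\gamma$ commuting with $S$, such that $J-\sigma$ has only positive weights and the orbit of $c(\sigma)$ is closed.
\end{proposition}

\begin{proof}
By the Hilbert--Mumford theorem \cite{K}, there is a cocharacter $\gamma_1$ such that $c_0:=\lim_{t\to0}\gamma_1(t)\cdot c(J)$ exists and has closed orbit. Let $F$ be the fiber functor defined by $J$. Filter $F(V^{\otimes m})\cong F(V)^{\otimes m}$ decreasingly by $\gamma_1$-weights. The action $\rho_J$ preserves this filtration. By Schur--Weyl duality we get a functorial filtration of $F(W)$ for polynomial $W$, compatible with tensor products. It extends to all $W$ by tensoring with powers of $\det$.

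The functor $\gr F$ is a dimension-preserving fiber functor. So it is defined by a minimal cocycle $\sigma$ on some subgroup $S$, and $c(\sigma)$ is conjugate to $c_0$. The grading of $\gr F$ is a one-parameter group $\gamma(t)\in\U_1$ with $\sigma^{\gamma(t)}=\sigma$. Splitting the filtration on each simple module identifies the functors $F$ and $\gr F$. After this gauge transformation, $J-\sigma$ strictly raises degrees.

Write $S=L\ltimes U$, and let $\bar\sigma$ be the image of $\sigma$ under $S\to L$. With $\gamma_0$ as in \S\ref{sec:quant}, we have $c(\bar\sigma)=\lim_{t\to0}\gamma_0(t)\cdot c(\sigma)$. The orbit of $c(\sigma)$ is closed, so $\bar\sigma$ is gauge equivalent to $\sigma$ by Lemma~\ref{lem:c}. By Lemma~\ref{lem:gauge}, $S$ is conjugate to a subgroup of $L$. Hence $U=1$, and $S$ is virtually toral by Theorem~\ref{thm:torus}.

Finally, the generator $h$ of $\gamma$ satisfies $d_\sigma h=0$. There are no nonzero $1$-coboundaries, so $h\in\g^S$ by Lemma~\ref{lem:coh}. Thus $\gamma$ is a cocharacter of $\bG$ commuting with $S$.
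\end{proof}

\begin{proposition}\label{prop:exist}
Every Hopf $2$-cocycle for $\bG$ is gauge equivalent to some $J(S,\sigma,r)$ for which the orbit of $c(\sigma)$ is closed.
\end{proposition}

\begin{proof}
Take $S,\sigma,\gamma$ as in Proposition~\ref{prop:degen}, and write $J=K\sigma$. For an element $y$ with weight components $y_i$, $i\ge0$, put $y(h):=\sum h^iy_i$. Suppose that $r\in(\wedge^2\g)^S$ has weights in $[1,m-1]$ and that
\[
K(h)\equiv J_f(r(h)),\qquad \CYB(r(h))\equiv0\pmod{h^m}.
\]
For $m=1$ this holds with $r=0$. Let $z$ be the weight $m$ component of $K-J_f(r)$. Since $J_f(r)$ is $S$-invariant, the cocycle identity for $K\sigma$ gives
\begin{equation}\label{eq:obs}
E(r(h))\equiv h^md_\sigma z\pmod{h^{m+1}}.
\end{equation}
The element $h^{-1}r(h)$ solves the CYBE modulo $h^{m-2}$, a vacuous condition if $m\le2$. So $E_k(r(h))$ is divisible by $h^{m+k-2}$, and we may replace $E$ by $E_2$ in \eqref{eq:obs}. Thus $d_\sigma z$ is an $S$-invariant coboundary, and $\Alt$ kills it. Applying $\Alt$ to \eqref{eq:obs} gives $\CYB(r(h))\equiv0\pmod{h^{m+1}}$. Then $E(r(h))\equiv0\pmod{h^{m+1}}$, so $d_\sigma z=0$.

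By Lemma~\ref{lem:coh}, $z=r_m/2+d_\sigma x$, where $r_m\in(\wedge^2\g)^S$ and $x\in\U_1$ have weight $m$. The gauge transformation by $1+x$ changes $K$ by $-d_\sigma x$, up to terms of weight greater than $m$. After this transformation, our hypotheses hold for $m+1$ with $r+r_m$ in place of $r$.

The infinite product of these gauge transformations stabilizes on each module, and $r_m=0$ for large $m$. In the limit we obtain $J=J_f(r)\sigma$ with $\CYB(r)=0$. Since $r$ has positive weights, it is nilpotent.
\end{proof}

\begin{lemma}\label{lem:center}
For a twisting datum $\mathbf d=(S,\sigma,r)$ for $\bG$, the center of $\Os(\bG)_{J(\mathbf d)}$ is contained in $\Os(\bG/Q(\mathbf d))$.
\end{lemma}

\begin{proof}
The center is a $\bG$-submodule. So it suffices to show that if all entries of $X_Wv$ are central, then $Q(\mathbf d)$ fixes $v\in W$. Put $K:=J_f(r)$, and choose $\gamma$ as in Lemma~\ref{lem:nilp}(3). By \eqref{eq:X}, centrality means that
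\begin{equation}\label{eq:central}
K\sigma(1\otimes v)=K_{21}\sigma_{21}(1\otimes v)\quad\text{as maps }W'\to W'\otimes W,\text{ for all }W'.
\end{equation}
By \eqref{eq:pi}, $\pi(v)$ also satisfies \eqref{eq:central}, and hence so does $v-\pi(v)$. Suppose $v-\pi(v)\ne0$, and let $v'$ be its component of lowest weight. Then $\sigma(1\otimes v')=\sigma_{21}(1\otimes v')$. So $Y_Wv'$ has central entries, which are scalars, and $v'=\pi(v')=0$. This contradiction shows that $v$ is $S$-invariant.

Now \eqref{eq:central} reads $(K-K_{21})(1\otimes v)=0$. Let $\varrho\in\g\otimes W$ be obtained by applying the second leg of $r$ to $v$. The term of degree one in $(K-K_{21})(1\otimes v)$ is $\varrho$. Every higher term is linear in $\varrho$ and involves at least one further copy of $r$, which raises the weight. So $\varrho$ has no component of lowest weight, that is, $\varrho=0$. Hence $Q_r$ fixes $v$.
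\end{proof}

\subsection{The classification}\label{sec:class-proof}

\begin{theorem}\label{thm:class}
Let $G$ be any affine algebraic group. Then $\mathbf d\mapsto J(\mathbf d)$ induces a bijection from equivalence classes of twisting data for $G$ to gauge classes of Hopf $2$-cocycles for $G$. The support of $J(\mathbf d)$ is $Q(\mathbf d)$.
\end{theorem}

\begin{proof}
The map is well defined by \eqref{eq:equiv}.

\smallskip\noindent{\it Step 1: existence.}
It suffices to show that a minimal cocycle $J$ for $G$ is gauge equivalent to some $J(\mathbf d)$ with $Q(\mathbf d)=G$. Choose a faithful module $V$ such that $G$ is the stabilizer of a vector in a $\bG$-module. For reductive $G$ any faithful $V$ will do. In general $G\subseteq\GL(V_0)$ is the stabilizer of a line, on which it acts by a character $\chi$. We take $V:=V_0\oplus\chi^{-1}$. Then $G$ is the stabilizer of a vector for the reductive subgroup $\GL(V_0)\times\Gm$, and hence also for $\bG$.

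By Proposition~\ref{prop:exist}, $J$ is gauge equivalent on $\bG$ to some $J(\mathbf d)$. Put $Q:=Q(\mathbf d)$. On $Q$, the cocycle $J(\mathbf d)$ is gauge equivalent to a minimal cocycle on a subgroup. By Lemma~\ref{lem:gauge}, after conjugating $\mathbf d$ we may assume that $G\subseteq Q$ and $J(\mathbf d)=J^y$ with $y\in\U_1(Q)$.

By Lemma~\ref{lem:center}, $\phi_y$ maps the center $\Os(\bG/G)$ into $\Os(\bG/Q)$. The bijection $\phi_y$ is the identity on $\Os(\bG/Q)$, so $\Os(\bG/G)\subseteq\Os(\bG/Q)$. By the choice of $V$, this gives $Q=G$. By Lemma~\ref{lem:nilp}, $\mathbf d$ is a datum for $G$.

\smallskip\noindent{\it Step 2: the orbit of $c(\sigma)$ is closed for every minimal $\sigma$ on a virtually toral $S\subseteq\bG$.}
Apply Step 1 to $(S,\sigma)$. We get a datum $(S_0,\sigma_0,r)$ for $S$ such that $c(\sigma_0)$ has closed orbit. A nilpotent element of $\wedge^2\Lie(S)$ is zero. So $\sigma$ is gauge equivalent to $\sigma_0$.

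\smallskip\noindent{\it Step 3: uniqueness.}
Embed $G$ in $\bG$, and suppose that $J(S,\sigma,r)^x=J(S',\sigma',r')$ with $x\in\U_1(G)$. We show that $x=ga$, with $g\in\bG$ and $a\in\U_1(S)$, and that $ga$ carries the first datum to the second as in \eqref{eq:equiv}. This suffices, because $g=xa^{-1}\in\U_1(G)$ forces $g\in G$. The claim concerns only $\bG$, so we allow any $x\in\U_1$.

By Lemma~\ref{lem:nilp}(3), $c(\sigma)$ and $c(\sigma')$ lie in the closure of one orbit. By Step 2 they are conjugate. By Lemmas~\ref{lem:c} and~\ref{lem:gauge}, we may therefore assume $(S',\sigma')=(S,\sigma)$.

Let $\Gamma\subseteq\bG$ be the stabilizer of $c(\sigma)$. It is reductive, since the orbit is closed, and it contains the centralizer $Z$ of $S$. By the same two lemmas, each element of $\Gamma$ is the restriction to $V$ of a gauge transformation $ga$ fixing $\sigma$, with $g$ normalizing $S$. It conjugates $\sigma^{-1}r\sigma$ to $\sigma^{-1}(g\cdot r)\sigma$. So $\Gamma$ acts rationally on $(\wedge^2\g)^S$, by $r\mapsto g\cdot r$.

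Let $\mathcal N\subseteq(\wedge^2\g)^S$ be the reduced cone of nilpotent solutions of the CYBE. By Lemma~\ref{lem:nilp}, $\Os(\mathcal N)^Z=\C$. So the $Z$-equivariant morphisms $\mathcal N\to\End(V\otimes V)$ form a finite-dimensional space. Hence only finitely many homogeneous terms of $J_f(r)^{\pm1}$ are nonzero on $V\otimes V$ for $r\in\mathcal N$. By \eqref{eq:equiv} we get a $\bG$-equivariant morphism
\[
\Psi:\mathcal X:=\bG\times^\Gamma\mathcal N\longrightarrow\End(V\otimes V),\qquad [y,r]\mapsto y\cdot c(J(S,\sigma,r)).
\]
We claim that $\Psi$ is a closed embedding. Its restriction to the zero section $\bG/\Gamma$ is one, by Step 2. Its differential at $[1,0]$ is
\[
(\xi,r)\mapsto[\xi\otimes1+1\otimes\xi,\,c(\sigma)]+\sigma^{-1}\tau r\sigma .
\]
If this vanishes, then $r=b-\tau b\tau$, where $b:=\sigma(\xi\otimes1+1\otimes\xi)\sigma^{-1}$. By \eqref{eq:pi}, $\pi(b)$ commutes with $\tau$. So $r=\pi(r)=0$, and then $\xi\in\Lie(\Gamma)$. Thus $\Psi$ is unramified along the zero section.

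Let $I$ be the ideal of the zero section. It follows that $\Psi^*$ maps onto $\Os(\mathcal X)/I^m$ for every $m$. Since $\Os(\mathcal X)^{\bG}=\C$, each isotypic component of $\Os(\mathcal X)$ is finite-dimensional. Since $\mathcal N$ is a cone, $\bigcap I^m=0$, so each component meets $I^m$ trivially for large $m$. By complete reducibility, $\Psi^*$ is surjective. This proves the claim.

Now $\Psi[x|_V,r]=\Psi[1,r']$. Hence $x|_V\in\Gamma$, and it sends $r$ to $r'$. Write $x|_V=(ga)|_V$ as above. Both $x$ and $ga$ carry $J(S,\sigma,r)$ to $J(S,\sigma,r')$, so $x=ga$ by Lemma~\ref{lem:c}.

\smallskip\noindent{\it Step 4: the support.}
Let $H$ be the support of $J(\mathbf d)$. By Step 1, $J(\mathbf d)$ is gauge equivalent to some $J(\mathbf d')$ with $Q(\mathbf d')=H$. By Step 3, $\mathbf d$ and $\mathbf d'$ are equivalent. So $Q(\mathbf d)$ is conjugate to $H$.
\end{proof}

A reductive subgroup of a connected solvable group is diagonalizable. We obtain the classification sought in \cite[Question~4.16]{G3}.

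\begin{corollary}
Let $G$ be connected solvable, with unipotent radical $U$. Gauge classes of Hopf $2$-cocycles for $G$ correspond to conjugacy classes of triples $(S,q,r)$. Here $S\subseteq G$ is diagonalizable, $q$ is a nondegenerate alternating bicharacter on $X(S)$, and $r\in(\Lie(G)\wedge\Lie(U))^S$ solves the CYBE. The cocycle is minimal if and only if $SQ_r=G$. \qed
\end{corollary}

\subsection{The virtually toral factor}

The pairs $(S,\sigma)$ are parametrized in \cite{G4}. We need the following description.

\begin{proposition}\label{prop:toral}
Let $\sigma$ be a minimal cocycle on a virtually toral group $S$. Then the following hold:
\begin{enumerate}
\item $\Os(S)_\sigma$ is a free left and right module of finite rank over a quantum torus.
\item $\sigma$ is gauge equivalent to $e^{\rho/2}\psi$, where $\rho\in(\wedge^2\Lie(S))^S$ and $\psi$ is a cocycle on a finite subgroup of $S$.
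\end{enumerate}
\end{proposition}

\begin{proof}
(1) The left action of $S^\circ$ grades $A:=\Os(S)_\sigma$ by $\Lambda:=X(S^\circ)$. The grading is strong, since the matrices $X_W$ are invertible. The component $A_0$ is a twist of $\Os(S/S^\circ)$, so it is finite-dimensional and semisimple.

For $\nu\in\Lambda$, choose $a_j\in A_\nu$ and $b_j\in A_{-\nu}$ with $\sum a_jb_j=1$. The maps $c\mapsto\sum a_jcb_j$ define an action of $\Lambda$ by graded automorphisms on the centralizer of $A_0$. This action permutes the primitive central idempotents $e_i$ of $A_0$, transitively because $A$ is simple. Let $\Lambda'$ be the kernel of this permutation action. It is $S$-stable and of finite index.

For $\lambda\in\Lambda'$, the space $e_iA_\lambda$ is an invertible bimodule over the matrix algebra $e_iA_0$. Its elements commuting with $A_0$ therefore form a line $\C u_{i,\lambda}$. We have $u_{i,\lambda}u_{i,\mu}=q(\lambda,\mu)u_{i,\mu}u_{i,\lambda}$ for an alternating bicharacter $q$. By transitivity, $q$ is independent of $i$, and hence it is $S$-invariant. The units $\sum_iu_{i,\lambda}$, for $\lambda$ in a basis of $\Lambda'$, and their inverses generate the required quantum torus.

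(2) The $S$-invariant alternating bicharacters on $\Lambda'$ form a diagonalizable group with Lie algebra $(\wedge^2\Lie(S))^S$. So $qe^{-\rho}$ has finite order for some $\rho$ in this Lie algebra. Replacing $\sigma$ by $e^{-\rho/2}\sigma$ multiplies the product $A_\lambda\otimes A_\mu\to A_{\lambda+\mu}$ by $e^{-\rho(\lambda,\mu)/2}$. The new algebra is free of finite rank over a commutative Laurent polynomial ring. So it has a nonzero finite-dimensional module, and $e^{-\rho/2}\sigma$ has finite support.
\end{proof}

\section{Ring-theoretic properties of twisted algebras}\label{sec:ring}

\subsection{The Noetherian property}

\begin{theorem}\label{thm:noeth}
Let $G$ be any affine algebraic group, $J$ a Hopf $2$-cocycle for $G$, and $B$ a finitely generated commutative $G$-algebra. Then $B_J$ is left and right Noetherian. In particular, $\Os(G)_J$ and ${}_J\Os(G)_J$ are Noetherian.
\end{theorem}

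\begin{proof}
The algebra $B$ is an equivariant quotient of $\Sym V$ for some faithful module $V$. So we may assume that $G=\GL(V)$ and $B=\Sym V$. Gauge transformations do not change the isomorphism class of $B_J$, so we may take $J,S,\sigma,\gamma$ as in Proposition~\ref{prop:degen}.

Let $N$ exceed all weights of $\gamma$ on $V$. Give an element of degree $i$ and weight $j$ the filtration degree $Ni-j$. This is an increasing filtration of $B_J$ by nonnegative integers, with $\gr B_J=B_\sigma$. So it suffices to treat $B_\sigma$.

Let $A:=\Os(S)_\sigma$. By \eqref{eq:X}, the map $b\mapsto Y_Bb$ is an algebra isomorphism $B_\sigma\to(B\otimes A)^S$. By Proposition~\ref{prop:toral}(1), $A$ is Noetherian, and hence so is the polynomial ring $C:=B\otimes A$. The Reynolds operator gives $IC\cap C^S=I$ for every right ideal $I$ of $C^S$, and similarly on the left. So $C^S$ is Noetherian.

Finally, ${}_J\Os(G)_J$ is the twist of the $(G\times G)$-algebra $\Os(G)$ by $J'\boxtimes J$, where $J'$ is obtained from $J^{-1}$ by applying the antipode to both factors.
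\end{proof}

\subsection{The domain property}

We use Merkurjev's theorem \cite{Me}. If $G$ is a connected reductive group over an algebraically closed field and $\pi_1(G)$ is torsion free, then the Grothendieck group of coherent sheaves on a quasi-projective $G$-variety is generated by equivariant sheaves.

\begin{theorem}\label{thm:domain}
Let $G$ be connected. Then $\Os(G)_J$ is a domain for every $J$ if and only if $\pi_1(G)$ is torsion free.
\end{theorem}

\begin{proof}
Write $G=UL$ as in \S\ref{sec:quant}, so that $\pi_1(G)=\pi_1(L)$. Filter $\Os(G)$ by the socle filtration for right translations by $U$. Since $U$ acts trivially on the associated graded algebra, $\gr\Os(G)_J=\gr\Os(U)\otimes\Os(L)_{\bar J}$, where $\bar J$ is the image of $J$ on $L$. Here $\gr\Os(U)$ is a connected graded commutative Hopf algebra, hence a polynomial ring. Also $\Os(L)_{\bar J}$ is a subalgebra of $\Os(G)_J$, and every cocycle for $L$ occurs as $\bar J$. So we may assume that $G$ is reductive.

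Suppose $\pi_1(G)$ is torsion free, and that $ab=0$ for nonzero $a,b\in A=\Os(G)_J$. The description of the maximal ideals shows that $A$ has no proper nonzero $G$-stable ideal. So there is an identity $1=\sum_ic_i\,g_i(a)\,c_i'$ with $g_i\in G$, and a similar one for $b$. Apply Proposition~\ref{prop:reduce}, with $R$ so large that these identities hold in $A_R$ and $G_\Omega$ has the same root datum as $G$. Under the homomorphism
\[
A_R\to C:=(\Os(G_\Omega)\otimes\bar A)^\Sigma,\qquad a\mapsto\bigl(g\mapsto\overline{g(a)}\bigr),
\]
both $a$ and $b$ have nonzero images. So it suffices to show that $C$ is a domain.

Write $\bar A=\End(M)$ with $\dim M=d$. Then $C$ is an Azumaya algebra of degree $d$ over the irreducible variety $G_\Omega/\Sigma$. We must show that its generic fiber has index $d$. Its Severi--Brauer scheme is $\mathcal Y:=G_\Omega\times^\Sigma\mathbb P(M)$. For a coherent sheaf $\mathcal F$ on $\mathcal Y$, let $\chi_1(\mathcal F)$ be the Euler characteristic of $\mathcal F(1)$ on the geometric generic fiber. This is additive in $\mathcal F$. If the index is $i$, the generic fiber contains a twisted linear subvariety of dimension $i-1$. The structure sheaf of its closure has $\chi_1=i$.

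A $G_\Omega$-equivariant sheaf on $\mathcal Y$ is induced from a $\Sigma$-equivariant sheaf $\mathcal F_0$ on $\mathbb P(M)$. The spaces $H^j(\mathcal F_0(1)\otimes M)$ are $\Sigma$-equivariant $\bar A$-modules, so they are free. Hence $d$ divides $\dim H^j(\mathcal F_0(1))$. By Merkurjev's theorem, $d$ divides every value of $\chi_1$. So $i=d$.

Conversely, suppose $\pi_1(G)$ has an element of prime order $\ell$. By \cite[Theorem~2.27]{St}, $G$ has a subgroup $\Gamma\cong(\Z/\ell)^2$ that lies in no torus. Let $\tilde G\to G$ be a central isogeny such that $\tilde G$ has simply connected derived group. Two commuting semisimple elements of $\tilde G$ lie in a torus, so the preimage $\tilde\Gamma$ of $\Gamma$ is nonabelian. It therefore has an irreducible module $M$ of dimension $\ell$.

Now $\End(M)\cong\Os(\Gamma)_\psi$ for a minimal cocycle $\psi$, and $\Os(G)_\psi\cong(\Os(G)\otimes\End M)^\Gamma$ has rank $\ell^2$ over its center $\Os(G/\Gamma)$. It acts on $(\Os(\tilde G)\otimes M)^{\tilde\Gamma}$, which has rank $\ell$. So its generic fiber is not a division algebra, and it is not a domain.
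\end{proof}

\section{The normal family}\label{sec:normal}

Let $\Lambda$ be a finitely generated abelian group, $\eta\in Z^2(\Lambda,\C^\times)$ a normalized cocycle, and $V$ a finite-dimensional vector space. Let $\ell:V\to\Hom(\Lambda,\C)$ be linear and let $\omega\in\wedge^2V^*$. As in \cite[Definition~2.12]{G3}, the algebra $A(\Lambda,\eta;V,\ell,\omega)$ is generated by elements $x^\lambda$ ($\lambda\in\Lambda$) and $P_v$ (linear in $v\in V$), with $x^0=1$ and
\[
x^\lambda x^\mu=\eta(\lambda,\mu)x^{\lambda+\mu},\qquad [P_v,x^\lambda]=\ell(v)(\lambda)x^\lambda,\qquad [P_v,P_w]=\omega(v,w).
\]
For $\alpha\in\Hom(\Lambda,\C)$ and $\beta\in V^*$, let $\partial_{\alpha,\beta}$ be the derivation with $x^\lambda\mapsto\alpha(\lambda)x^\lambda$ and $P_v\mapsto\beta(v)$.

Our induction passes through disconnected groups. So let $G=T\ltimes U$, with $T$ {\bf diagonalizable} and $U$ unipotent, and let $\Lambda:=X(T)$. A {\bf normal form} for $\Os(G)_J$ is a $T$-equivariant isomorphism with an algebra $A(\Lambda,\eta;V,\ell,\omega)$. Here $V$ is a $T$-module of dimension $\dim U$, the data $\ell$ and $\omega$ are $T$-invariant, and $x^\lambda$ has weight $\lambda$.

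\subsection{Induction and derivations}

\begin{lemma}\label{lem:ind}
Let $H=T_1\ltimes U_1$ with $T_1\subseteq T$ and $U_1\subseteq U$, and let $J$ be a cocycle for $H$. Then $G/H$ is affine. If $\Os(H)_J$ has a normal form, so does $\Os(G)_J$.
\end{lemma}

\begin{proof}
Choose a $T_1$-stable complement $\mathfrak c$ to $\Lie(U_1)$ in $\Lie(U)$, adapted to the lower central series. Then $(c,u)\mapsto\exp(c)u$ is an isomorphism $\mathfrak c\times U_1\to U$, and $G\cong T\times^{T_1}(\mathfrak c\times H)$. So $G/H\cong T\times^{T_1}\mathfrak c$ is affine. With $C:=\Os(\mathfrak c)\otimes\Os(H)_J$, we get
\[
\Os(G)_J\cong\bigoplus_{\lambda\in\Lambda}t^\lambda\otimes C_{\lambda|T_1}\subseteq\C[\Lambda]\otimes C .
\]
The algebra $C$ has the form $A(X(T_1),\eta;V,\ell,\omega)$ with $\dim V=\dim U$. Choose a basis of weight vectors $v_i$ of $V$ in which each $v_i$ pairs nontrivially under $\omega$ with at most one other. Lift their weights to $\mu_i\in\Lambda$, so that zero lifts to zero and paired vectors get opposite lifts. Then the elements $t^\lambda\otimes x^{\lambda|T_1}$ and $t^{\mu_i}\otimes P_{v_i}$ give a normal form.
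\end{proof}

\begin{lemma}\label{lem:der}
Let $C=A(\Lambda,\eta;V,\ell,\omega)$ carry a $T$-action as above, and suppose that no $P_v\ne0$ is central. Let $\delta$ be a derivation of weight $\chi$.
\begin{enumerate}
\item If $x^\chi$ is not central, then $\delta=\ad a$ with $a$ of weight $\chi$.
\item If $\chi=0$, then $\delta=\ad a+\partial_{\alpha,\beta}$ with $a$ and $\beta$ invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero weight spaces of $V$ generate a Weyl algebra, which is a tensor factor of $C$. Modulo inner derivations, $\delta$ kills this factor and preserves the other one. So we may assume that $V=V^T$.

Suppose $\Lambda$ is free. By \cite[Lemma~2.14 and Theorem~5.11]{G3}, every derivation is the sum of an inner derivation and of derivations $x^\lambda\partial_{\alpha,\beta}$ with $x^\lambda$ central. Taking components of weight $\chi$ proves both claims.

In general, choose a free abelian group $\tilde\Lambda$ mapping onto $\Lambda$, and a lift $\tilde\chi$ of $\chi$, with $\tilde\chi=0$ in case (2). Apply the free case to the derivation $t^{\tilde\chi}\otimes\delta$ of $\bigoplus_{\tilde\lambda}t^{\tilde\lambda}\otimes C_\lambda$. In case (2), $\alpha$ factors through $\Lambda$, because this derivation kills the central elements $t^\kappa\otimes1$ with $\kappa\in\ker(\tilde\Lambda\to\Lambda)$.
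\end{proof}

\subsection{The normal form theorem}

\begin{theorem}\label{thm:normal}
For $G=T\ltimes U$ and every Hopf $2$-cocycle $J$, the algebra $\Os(G)_J$ has a normal form. In particular, if $G$ is connected solvable, then
\[
\Os(G)_J\cong A(X(T),\eta;V,\ell,\omega),\qquad \dim V=\dim U,
\]
and \cite[Conjecture~5.6]{G3} holds.
\end{theorem}

\begin{proof}
We use induction on $\dim U$, the case $U=1$ being clear. Every closed subgroup of $G$ is conjugate to one as in Lemma~\ref{lem:ind}. So we may assume that $J$ is minimal, and hence that $A:=\Os(G)_J$ is simple.

Choose a $T$-stable central subgroup $N\cong\Ga$ of $U$. Put $\bar G:=G/N$, $\bar U:=U/N$ and $A':=A^N=\Os(\bar G)_{\bar J}$. A generator of $\Lie(N)$ acts on $A$ as a surjective locally nilpotent derivation. Choose a weight vector $z\in A$, of weight $\chi$, that it sends to $1$. Then $A=A'[z;\delta]$ and $\Lie(U)z\subseteq A'$. Thus $\delta$ commutes with $\Lie(U)$ modulo inner derivations.

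Let $H=T_1\ltimes U_1$, with $T_1\subseteq T$, be the support of $\bar J$. The center of $A'$ is $\Os(\mathcal Y)$, where $\mathcal Y:=\bar G/H$. On $\mathcal Y$, the derivation $\delta$ is a $\bar U$-invariant vector field of weight $\chi$. A proper $\delta$-stable ideal of $\Os(\mathcal Y)$ generates a proper ideal of $A$. So this vector field is tangent to no proper nonempty closed subvariety. We claim that $U_1$ is normal in $\bar G$ and has codimension at most one in $\bar U$.

\smallskip\noindent{\it Case 1: $\chi$ is nontrivial on $T_1$.}
The weights of $\Os(\mathcal Y)^{\bar U}=\Os(T/T_1)$ are trivial on $T_1$, so $\delta$ kills this algebra. Hence $T_1=T$ and $\mathcal Y=\bar U/U_1$. The vector field comes from the right action of a one-parameter subgroup of $N_{\bar U}(U_1)/U_1$, whose orbits are closed. So $\dim\mathcal Y\le1$, and the claim follows.

\smallskip\noindent{\it Case 2: $\chi$ is trivial on $T_1$.}
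Multiplying $z$ by a unit in $\Os(T/T_1)$, we may assume $\chi=0$. The vector field is then $\bar G$-invariant, so it comes from an element of $\Lie(N_{\bar G}(H)/H)$. The algebraic hull of this element is a group $\Gm^l\times\Ga^m$ with $m\le1$. It acts on $\mathcal Y$ on the right with closed orbits, and hence transitively. So $H$ is normal and $\bar G/H$ is this group. The claim follows, and $T$ acts trivially on $\bar U/U_1$.

\smallskip
Put $G'':=T\ltimes U_1$. By induction, $A'':=\Os(G'')_{\bar J}$ has a normal form. Its center is $\Os(T/T_1)$, in which every nonzero weight vector is a unit. So no $P_v\ne0$ is central. By Lemma~\ref{lem:der}, a derivation of $A''$ of weight $\chi$ has the form
\begin{equation}\label{eq:der}
\ad a+\partial_{\alpha,\beta},
\end{equation}
with $a$ of weight $\chi$ and $\beta$ invariant, and with $\alpha=0$, $\beta=0$ in Case 1. If $U_1=\bar U$, then $A'=A''$ and $\delta$ has this form. Adjoining $z-a$ as a new generator $P_v$ gives a normal form for $A$.

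Suppose instead that $U_1$ has codimension one. Let $y$ be a coordinate on $\bar G/G''\cong\mathbb A^1$ that vanishes at the base point. It is a central weight vector of $A'$. Choose a weight vector $\xi\in\Lie(U)$ with $\xi y=1$. Since $\xi$ is locally nilpotent, $A'=\ker(\xi|_{A'})\otimes\C[y]$. We identify this kernel $T$-equivariantly with $A'/yA'=A''$.

The derivation $\xi$ is surjective on $A'$. So after subtracting from $z$ an element of $A'$ of weight $\chi$, we have $\xi z=0$. Then $\delta$ commutes with $\xi$. Hence $\delta$ preserves $A''$, and $\delta(y)$ lies in the center of $A''$. In Case 1 this center is $\C$, and in Case 2 the element $\delta(y)$ has weight zero. In both cases $\delta(y)\in\C$. Write $\delta|_{A''}$ in the form \eqref{eq:der}. Adjoining $y$ and $z-a$ as new generators $P_v$ gives a normal form for $A$.

Finally, let $G$ be connected solvable and $J$ minimal. Then $\Os(G)_J$ is simple, so the data are jointly nondegenerate by \cite[Theorem~5.2]{G3}. Also $\operatorname{rank}\Lambda+\dim V=\dim G$. This proves both parts of \cite[Conjecture~5.6]{G3}.
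\end{proof}

\end{document}
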